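\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sExt}{\mathscr{E}xt}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[The regularity bound for normal surfaces]{A short proof of the Castelnuovo-Mumford regularity bound for normal surfaces}
\author{Claude}
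\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Eisenbud-Goto bound for all normal complex projective surfaces. This includes Lazarsfeld's theorem on nonsingular surfaces and Niu's theorem on surfaces with rational, Gorenstein elliptic and log canonical singularities. An elementary lemma on forms replaces both the study of the singular points and the description of the fibers of a generic projection of a surface.
\end{abstract}

\maketitle

\section{Introduction}

\noindent All varieties in this paper are reduced, irreducible and defined over $\nC$. A coherent sheaf $\sF$ on $\nP^n$ is \emph{$m$-regular} when $H^i(\sF(m-i))=0$ for every $i\geq 1$. A closed subvariety $X\subset\nP^n$ is $m$-regular when its ideal sheaf $\sI_X$ is, and $\reg X$ is the least $m$ with this property. The basic facts about this notion can be found in \cite[Section 1.8]{Laz04}.

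Our goal is a simple proof of the following statement.

\begin{theorem}\label{main}
Every nondegenerate normal projective surface $X\subset\nP^n$, $n\geq 4$, satisfies
$$\reg X\leq \deg X-\codim X+1.$$
\end{theorem}

\noindent Eisenbud and Goto \cite{EG84} conjectured this inequality in all dimensions. It is due to Gruson-Lazarsfeld-Peskine \cite{GLP83} for curves and to Lazarsfeld \cite{Laz87}, following work of Pinkham \cite{Pin86}, for nonsingular surfaces. Niu \cite[Theorem 1.1]{Niu15} obtained it for normal surfaces whose singular points are rational, Gorenstein elliptic or log canonical, and Niu-Park \cite[Section 3]{NP22} for normal Du Bois surfaces. The conjecture is false in general by McCullough-Peeva \cite{MP18}, and Han-Kwak \cite{HK24} showed that it fails for some non-normal surfaces. To our knowledge, the case of an arbitrary normal surface had not been settled.

The proofs in \cite{Laz87}, \cite{Niu15} and \cite{NP22} depend on showing that every fiber of a generic projection $X\to\nP^3$ is $3$-regular. On the nonsingular locus this comes from the structure theory of generic projections of surfaces. At a singular point one bounds the Loewy length of the fiber, using either the classification and multiplicity theory of the singularities in question \cite{Niu15} or a theorem of Brian\c{c}on-Skoda type \cite{NP22}. Our proof needs none of these ingredients.

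We fix a general hyperplane section $C$ of $X$ and show that every form of degree at least $\deg X-\codim X+1$ vanishing on $C$ lifts to a form vanishing on $X$. For this we project $C$ onto a nodal plane curve. Lazarsfeld's vector bundle construction then lifts those equations of $C$ which are at most quadratic in the eliminated variables. Bad fibers of the corresponding projection of $X$ do no harm here, because they lie over a finite subset of $\nP^3$, across which forms extend. To reach the remaining equations, we move the center of projection and differentiate (Lemma \ref{move}).

The kernel bundle and the use of its exterior powers are taken from \cite{Laz87}. Its treatment by duality follows \cite{Niu15}, where that idea is attributed to Ein. Lemma \ref{move} is a version of the classical fact that a variety with zero second fundamental form is linear. Differentiation with respect to a general linear form, and the filtration by degree in the eliminated variables, both appear in Green's work on generic initial ideals \cite{Gre98}; for differential methods in lifting problems see also \cite{Mez93}. Our contribution is to combine these ideas so that the fibers of the projection of $X$ need not be studied.

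\section{Spanning results for symmetric and exterior powers}

\noindent This section contains two lemmas that do not involve the surface. Let $U$ be a finite dimensional vector space. For a subspace $W\subset U$ and $0\leq j\leq k$, we write $W^{k-j}U^j\subset S^kU$ for the span of all products of $k-j$ elements of $W$ and $j$ elements of $U$. If a basis of $W$ is completed to a basis of $U$, this is the space of forms of degree $k$ that have degree at most $j$ in the added variables.

\begin{lemma}\label{move}
Assume $\dim U\geq 3$ and $k\geq 2$, and fix a subspace $J\subset S^kU$. If
$$W^{k-2}U^2\subset W^{k-1}U+J$$
for a general three dimensional subspace $W\subset U$, then $W^{k-1}U+J=S^kU$ for a general such $W$.
\end{lemma}

\begin{proof}
For a linearly independent triple $w=(w_1,w_2,w_3)$ in $U$ with span $W$, put $L_w:=W^{k-1}U+J$. Let $\Omega\subset U^{\oplus 3}$ be a nonempty Zariski open set of such triples on which the hypothesis holds and $\ell:=\dim L_w$ is constant. The space $L_w$ is spanned by the values at $w$ of the polynomial maps
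$$w\longmapsto w_{i_1}\cdots w_{i_{k-1}}u\quad (u\in U)\qquad\text{and}\qquad w\longmapsto F\quad(F\in J).$$
By the product rule, the first partial derivatives of these maps at $w$ lie in $W^{k-2}U^2$, and therefore in $L_w$.

Near any point of $\Omega$ we can select maps $\sigma_1,\dots,\sigma_\ell$ from this list whose values form a basis of $L_w$. Every first partial derivative of $\sigma_1\wedge\cdots\wedge\sigma_\ell$ then lies in the line $\wedge^\ell L_w$. Thus the map sending $w$ to the Pl\"ucker point of $L_w$ has zero differential. As $\Omega$ is connected, $L_w$ is a fixed subspace $L$. It contains $w_1^k$ for all $w\in\Omega$, so by density it contains $u^k$ for all $u\in U$. These powers span $S^kU$.
\end{proof}

We use two standard properties of regularity. An $a$-regular sheaf $\sF$ is $(a+1)$-regular, and $\sF(a)$ is globally generated. The tensor product of an $a$-regular and a $b$-regular vector bundle is $(a+b)$-regular. See \cite[Theorem 1.8.3 and Proposition 1.8.9]{Laz04}.

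\begin{lemma}\label{wedge}
Let $G$ be a $0$-regular vector bundle on $\nP^2$ and let $p\geq 1$. Then $\wedge^pG$ is $0$-regular. For $t\geq 0$, the space $H^0((\wedge^pG)(t))$ is spanned by the sections $a\cdot s_1\wedge\cdots\wedge s_p$ with $a\in H^0(\sO_{\nP^2}(t))$ and $s_i\in H^0(G)$.
\end{lemma}

\begin{proof}
Define a vector bundle $K$ by the exact sequence
$$0\longrightarrow K\longrightarrow H^0(G)\otimes\sO_{\nP^2}\longrightarrow G\longrightarrow 0.$$
Then $H^1(K)=0$ and $H^2(K(-1))\cong H^1(G(-1))=0$, so $K$ is $1$-regular. Hence $H^1(K\otimes G^{\otimes q}(t))=0$ for $q,t\geq 0$, and the multiplication map
$$H^0(G)\otimes H^0(G^{\otimes q}(t))\longrightarrow H^0(G^{\otimes (q+1)}(t))$$
is onto. By induction, the sections $a\cdot s_1\otimes\cdots\otimes s_p$ span $H^0(G^{\otimes p}(t))$. Both claims follow, since $G^{\otimes p}$ is $0$-regular and the surjection $G^{\otimes p}\to\wedge^pG$ splits in characteristic zero.
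\end{proof}

\section{Regularity bounds for normal surfaces}

\noindent We now turn to Theorem \ref{main}. Besides Bertini's theorem and duality, we rely on the following two classical results.

\begin{theorem}\label{classical}
\begin{itemize}
\item[(1)] A general linear projection to $\nP^2$ maps a nonsingular nondegenerate curve in $\nP^N$, $N\geq 3$, birationally onto a curve with at most nodes. In particular, its fibers have length at most $2$.
\item[(2)] If $X$ is a normal projective surface with dualizing sheaf $\omega_X$, then $H^1(\omega_X\otimes L)=0$ for every ample line bundle $L$.
\end{itemize}
\end{theorem}

\begin{proof}
For (1) see \cite[Section IV.3]{Har77}. Statement (2) is Serre dual to the vanishing $H^1(L^{-1})=0$ of \cite[Theorem 2]{Mum67}.
\end{proof}

Let $X\subset \nP^n$ be as in Theorem \ref{main}, and set
$$d:=\deg X,\qquad m:=d-\codim X+1=d-n+3.$$
Nondegeneracy gives $d\geq n-1$, so $m\geq 2$. Fix a general hyperplane $H$. Since $X$ has finitely many singular points, $C:=X\cap H$ is a nonsingular irreducible curve of degree $d$, nondegenerate in $H$. Put $U:=H^0(\sO_H(1))$, and let $J_k\subset S^kU$ be the space of restrictions to $H$ of forms of degree $k$ vanishing on $X$.

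Take a general three dimensional subspace $W\subset U$. Choose coordinates $T_0,\dots,T_n$ such that $H=\{T_0=0\}$ and $T_1,T_2,T_3$ restrict to a basis of $W$. As $W$ has no base point on $C$, we get a finite morphism
$$f=(T_0:T_1:T_2:T_3):X\longrightarrow\nP^3.$$
Over the plane $\Pi:=\{T_0=0\}\subset\nP^3$ it restricts to the projection $g:C\to\Pi$ given by $W$, to which Theorem \ref{classical}(1) applies. A subscript $\Pi$ will denote the restriction of a sheaf to this plane.

Let $j$ be $1$ or $2$; the next two lemmas hold for both values. Let $\mu$ run over the monomials of degree at most $j$ in $T_4,\dots,T_n$. Multiplication by these monomials defines
$$\varphi:B:=\bigoplus_\mu\sO_{\nP^3}(-\deg\mu)\longrightarrow f_*\sO_X.$$
A global section of $B(k)$ is a form $\sum a_\mu(T_0,\dots,T_3)\,\mu$ of degree $k$, and $\varphi$ restricts it to $X$. In the same way, sections of $B_\Pi(k)$ are forms on $H$, and
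$$H^0(B_\Pi)=\nC,\qquad H^0(B_\Pi(1))=U,\qquad H^0(B_\Pi(k))=W^{k-j}U^j\quad\text{for }k\geq 2.$$
The map $\varphi$ need not be surjective. We write
$$E:=\ker\varphi,\qquad \sQ:=\coker\varphi,\qquad G:=E^\vee(-2),\qquad r:=\rank B.$$

\begin{lemma}\label{kernel}
The support of $\sQ$ is finite and disjoint from $\Pi$, and the sequence
\begin{equation}\label{plane}
0\longrightarrow E_\Pi\longrightarrow B_\Pi\longrightarrow g_*\sO_C\longrightarrow 0
\end{equation}
is exact. On $Y:=\nP^3\setminus\Supp\sQ$ the sheaf $E$ is locally free of rank $r$, and
\begin{equation}\label{iso}
E(m)|_Y\cong\wedge^{r-1}G|_Y.
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in\Pi$, say with $T_1(y)\neq 0$. The fiber of $f_*\sO_X$ at $y$ is the coordinate algebra of $g^{-1}(y)$, which is generated by $T_4/T_1,\dots,T_n/T_1$. Having dimension at most $2$, it is spanned by these elements together with $1$. By Nakayama's lemma, $\varphi$ is surjective at $y$. So the closed set $\Supp\sQ$ misses a plane, and hence is finite.

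On $Y$ we have an exact sequence $0\to E\to B\to f_*\sO_X\to 0$. It restricts to the exact sequence (\ref{plane}), because $T_0$ is a nonzerodivisor on $f_*\sO_X$. A normal surface is Cohen-Macaulay, so $f_*\sO_X$ has local projective dimension at most one by the Auslander-Buchsbaum formula. Thus $E|_Y$ is locally free of rank $r$.

Since $g$ is birational onto a curve of degree $d$, the sequence (\ref{plane}) gives $c_1(E_\Pi)=-d-\sum_\mu\deg\mu$. There is one monomial of degree $0$ and there are $n-3$ of degree $1$, so
$$c_1(G_\Pi)=d-\sum_\mu(2-\deg\mu)=d-2-(n-3)=m-2.$$
Every line bundle on $Y$ extends to $\nP^3$, so $\det (G|_Y)\cong\sO_Y(m-2)$. On $Y$ we therefore have $\wedge^{r-1}G\cong G^\vee\otimes\det G\cong E(m)$.
\end{proof}

\begin{lemma}\label{dual}
The bundle $G_\Pi$ is $0$-regular, and $H^0(G)\to H^0(G_\Pi)$ is surjective.
\end{lemma}

\begin{proof}
By Serre duality on $\Pi$ and (\ref{plane}),
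\begin{align*}
H^1(G_\Pi(-1))^\vee&\cong H^1(E_\Pi)\cong\coker\big(\nC\to H^0(\sO_C)\big),\\
H^2(G_\Pi(-2))^\vee&\cong H^0(E_\Pi(1))\cong\ker\big(U\to H^0(\sO_C(1))\big).
\end{align*}
Both vanish because $C$ is integral and nondegenerate. This proves the first claim.

Let $\sM\subset f_*\sO_X$ be the image of $\varphi$. Since $\sQ$ has finite support, $\sExt^i(\sQ,\sO_{\nP^3})=0$ for $i\leq 2$. Together with duality for the finite morphism $f$, this gives
$$\sExt^1(\sM,\sO_{\nP^3})\cong\sExt^1(f_*\sO_X,\sO_{\nP^3})\cong f_*\omega_X(4).$$
Dualizing $0\to E\to B\to\sM\to 0$ and twisting by $\sO_{\nP^3}(-3)$, we obtain an exact sequence
$$0\longrightarrow B^\vee(-3)\longrightarrow G(-1)\longrightarrow f_*\omega_X(1)\longrightarrow 0.$$
Here $B^\vee(-3)$ is a sum of line bundles, so $H^1(G(-1))=0$ by Theorem \ref{classical}(2). The second claim now follows from the exact sequence $0\to G(-1)\to G\to G_\Pi\to 0$.
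\end{proof}

We can now translate these lemmas into statements about forms. Part (1) below is a special case of \cite{GLP83}, but it comes out of the same computation.

\begin{proposition}\label{lift}
Let $k\geq m$ and let $W\subset U$ be a general three dimensional subspace.
\begin{itemize}
\item[(1)] The curve $C\subset H$ is $m$-regular.
\item[(2)] The restriction map $W^{k-1}U\to H^0(\sO_C(k))$ is surjective.
\item[(3)] Every form in $W^{k-2}U^2$ that vanishes on $C$ belongs to $J_k$.
\end{itemize}
\end{proposition}

\begin{proof}
First take $j=1$. By (\ref{iso}) and Lemmas \ref{dual} and \ref{wedge}, the bundle $E_\Pi$ is $m$-regular. So (\ref{plane}) shows that $H^0(B_\Pi(t))\to H^0(\sO_C(t))$ is onto for $t\geq m-1$. This gives (2), and also $H^1(\sI_{C/H}(m-1))=0$. The same sequence gives
$$H^2(\sI_{C/H}(m-2))\cong H^1(\sO_C(m-2))\hookrightarrow H^2(E_\Pi(m-2))=0.$$
For $i\geq 3$ we have $H^i(\sI_{C/H}(m-i))\cong H^i(\sO_H(m-i))=0$. This proves (1).

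Now take $j=2$. By (\ref{plane}), a form $F\in W^{k-2}U^2$ vanishing on $C$ is a section of $E_\Pi(k)\cong(\wedge^{r-1}G_\Pi)(k-m)$. By Lemma \ref{wedge}, it is a sum of terms
$$a\cdot s_1\wedge\cdots\wedge s_{r-1},\qquad a\in H^0(\sO_\Pi(k-m)),\quad s_i\in H^0(G_\Pi).$$
Each $a$ extends to $\nP^3$, and so does each $s_i$ by Lemma \ref{dual}. In view of (\ref{iso}), $F$ therefore extends to a section $\widetilde F$ of $E(k)\subset B(k)$ over $Y$. As $B$ is locally free and $\nP^3\setminus Y$ is finite, $\widetilde F$ extends to a global section of $B(k)$. This is a form of degree $k$ on $\nP^n$ whose restriction to $H$ is $F$. It vanishes on the dense open subset $f^{-1}(Y)$ of $X$, and hence on $X$.
\end{proof}

The space $J_k$ does not depend on $W$, so we are free to vary $W$. This completes the argument.

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\geq m$ and let $W$ be general. Given $F\in W^{k-2}U^2$, Proposition \ref{lift}(2) provides $F_1\in W^{k-1}U\subset W^{k-2}U^2$ with the same restriction to $C$. Then $F-F_1\in J_k$ by Proposition \ref{lift}(3). Thus $W^{k-2}U^2\subset W^{k-1}U+J_k$, and Lemma \ref{move} yields
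$$S^kU=W^{k-1}U+J_k.$$
So any form of degree $k$ on $H$ vanishing on $C$ is congruent modulo $J_k$ to an element of $W^{k-1}U$. That element also vanishes on $C$, and so lies in $J_k$ by Proposition \ref{lift}(3). We have shown that
\begin{equation}\label{onto}
H^0(\sI_X(k))\longrightarrow H^0(\sI_{C/H}(k))\quad\text{is surjective for all }k\geq m.
\end{equation}

Finally, the exact sequence
$$0\longrightarrow\sI_X(k-1)\longrightarrow\sI_X(k)\longrightarrow\sI_{C/H}(k)\longrightarrow 0$$
shows that $H^i(\sI_X(k-1))\to H^i(\sI_X(k))$ is injective whenever $i\geq 1$ and $k\geq m-i+1$. For $i=1$ this follows from (\ref{onto}), and for $i\geq 2$ from Proposition \ref{lift}(1). Hence $H^i(\sI_X(m-i))$ embeds in $H^i(\sI_X(k))$ for $k\gg0$, which is zero by Serre vanishing. Therefore $X$ is $m$-regular.
\end{proof}

\begin{remark}
The same proof applies to any nondegenerate surface $X\subset\nP^n$ with finitely many singular points, normal or not. Let $\nu:X'\to X$ be the normalization, which is an isomorphism over a neighborhood of $C$. One only has to replace $f_*\sO_X$ by $(f\nu)_*\sO_{X'}$ in the definition of $\varphi$, and to apply Theorem \ref{classical}(2) to the ample bundle $\nu^*\sO_X(1)$. Arbitrary one dimensional singular loci cannot be allowed: the counterexample $X_6\subset\nP^4$ of \cite{HK24} is singular along three lines.
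\end{remark}

\end{document}
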